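\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{follow}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Steiner symmetrization in a magnetic field]{Currents, reflections and Steiner symmetrization for the magnetic Dirichlet Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the lowest Dirichlet eigenvalue of a planar Schr\"odinger operator with a constant magnetic field. We prove that Steiner symmetrization never increases it, for every open set and every field strength. It follows that the equilateral triangle minimizes this eigenvalue among triangles of given area, and the square among quadrilaterals of given area. For rectangles of given area, we prove that the eigenvalue is a strictly increasing function of the aspect ratio. This establishes Krej\v{c}i\v{r}\'{\i}k's conjecture on the optimal magnetic rectangle. The proofs use the stream function of the current. Its sum and its difference with the density solve a real elliptic system that obeys a comparison principle. Reflections then determine the sign of the derivative of the eigenvalue under suitable deformations of the domain.
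\end{abstract}

\maketitle
\tableofcontents

\noindent{\bf AMS Mathematics Subject Classification:} 35P15, 35J10, 35B51, 81Q10\\
{\bf Keywords:} magnetic Laplacian, Steiner symmetrization, isoperimetric inequality, stream function

\section{Statement of the problem and results}\label{sec:intro}

We study how the ground state energy of a charged particle confined to a planar region depends on the shape of the region. The magnetic field is transverse and equal to a constant $b>0$. For an open set $\Omega\subset\R^2$ and a vector potential $A$, let
$$
\EE_A(u):=\int_\Omega|(\nabla-iA)u|^2 .
$$
With $A_0(x,y):=(0,bx)$, the bottom of the spectrum of the magnetic Dirichlet Laplacian on $\Omega$ is
\begin{equation}\label{eq:lambda}
\lambda(\Omega):=\inf\{\EE_{A_0}(u):\ u\in C_0^\infty(\Omega),\ \|u\|=1\}.
\end{equation}
It decreases when $\Omega$ is enlarged. It is invariant under Euclidean motions, including reflections, whose effect on the field is undone by complex conjugation.

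The \emph{Steiner symmetrization} of $\Omega$ centers each horizontal section $\Omega^y:=\{x:(x,y)\in\Omega\}$:
$$
\Omega^*:=\{(x,y):\ |x|<|\Omega^y|/2\}.
$$
Without a magnetic field, this operation lowers the ground state energy. P\'olya and Szeg\H{o} \cite{PS} deduced from this fact the optimal triangle and the optimal quadrilateral. Their argument rearranges a positive ground state. In a magnetic field the ground state is complex and carries a current, and rearranging its modulus gives no control of the energy of that current.

Our main result, Theorem \ref{thm:steiner}, is that nevertheless
\begin{equation}\label{eq:main}
\lambda(\Omega^*)\le\lambda(\Omega)\quad\text{for every open set $\Omega$ and every $b>0$.}
\end{equation}
Corollary \ref{cor:polygons} extends the theorems of P\'olya and Szeg\H{o} on triangles and quadrilaterals to all field strengths. Theorem \ref{thm:rect} shows that, among rectangles of fixed area, $\lambda$ increases strictly with the aspect ratio.

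\subsection{The current and its stream function}\label{subsec:stream}

A one-dimensional stream function appears in the treatment of edge currents by Dombrowski, Hislop, and Soccorsi \cite{DHS}. Let $u=e^{iky}\psi(x)$, with $\psi$ real, solve $(-i\nabla-A_0)^2u=\mu u$. Its current is an exact derivative:
\begin{equation}\label{eq:1d}
2(k-bx)\psi^2=F',\qquad bF:=(\psi')^2-\big((k-bx)^2-\mu\big)\psi^2 .
\end{equation}
In \cite[Proposition 2.1]{DHS}, this integration by parts turns the Feynman--Hellmann derivative of a band function into a boundary term, whose sign is then analyzed by reflection symmetry. In \cite[Proposition 4.1]{DHS}, following Iwatsuka \cite{Iw}, the sign of $F$ is used to control the eigenfunction.

We work without translation invariance. The current $\im(\bar u(\nabla-iA)u)$ of a solution is divergence free, so locally it equals $\frac12\nabla^\perp F$ for a \emph{stream function} $F$. Where $u\neq0$, the functions $p=|u|^2+F$ and $q=|u|^2-F$ satisfy
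\begin{equation}\label{eq:sys}
\Delta p=\frac{|\nabla p|^2}{p+q}-(\mu+b)(p+q),\qquad
\Delta q=\frac{|\nabla q|^2}{p+q}-(\mu-b)(p+q).
\end{equation}
We shall only use the converse: we solve \eqref{eq:sys} and build states from its solutions.

\subsection{Reflection symmetry}\label{subsec:reflection}

The system \eqref{eq:sys} is real, homogeneous of degree one, and invariant under reflections. For $\mu\ge b$, both right sides are nonincreasing in $p+q$. This gives a comparison principle, and the Dirichlet ground state energy always lies in this range.

Let $H$ be an open half-plane and let $\sigma_H$ be the reflection across $\partial H$. We say that $H$ is \emph{reflecting} for $\Omega$ if
$$
\sigma_H(\Omega\cap H)\subset\Omega .
$$
We construct a ground state satisfying $|u|\le|u|\circ\sigma_H$ on $\Omega\cap H$ for all such $H$. The derivative of the eigenvalue under a deformation is a boundary integral of $|\nabla u|^2$. For the deformations that we use, these inequalities fix its sign.

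\subsection{Relation to earlier work}\label{subsec:earlier}

Erd\H{o}s \cite{Er} proved that the disk minimizes $\lambda$ among domains of given area. A quantitative version is due to Ghanta, Junge, and Morin \cite{GJM}. These arguments compare a domain with a disk, where the problem is one-dimensional, and they do not compare two non-radial domains. Laugesen, Liang, and Roy \cite{LLR} obtained sharp \emph{upper} bounds for triangles and parallelograms, under a normalization involving the moment of inertia.

Krej\v{c}i\v{r}\'{\i}k \cite{Kr} conjectured that the square minimizes $\lambda$ among rectangles of given area or given perimeter, for every $b$. His results in this direction concern weak fields. A Neumann counterpart is studied by Vu \cite{Vu}. To our knowledge, neither this conjecture nor \eqref{eq:main} had been proved for arbitrary fields.

Several of our tools have predecessors.
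\begin{itemize}
\item Lemma \ref{lm:lower} is an energy splitting in the manner of Lassoued and Mironescu \cite{LM}. The comparison of the stream function with the density is the cost function method used in \cite{AJR,CR} for one-dimensional profiles.
\item Reflection arguments for cooperative systems go back to Troy \cite{Tr}.
\item For real eigenfunctions, reflections are combined with Hadamard's formula in \cite{HKK}. See \cite{HLXY} for a related approach to polygons.
\item The deformation in section \ref{sec:steiner} is Solynin's continuous symmetrization \cite{So}.
\end{itemize}
The new point is that \eqref{eq:sys} makes these tools available for the magnetic operator on a general domain. We do not determine the cases of equality in \eqref{eq:main}, and we prove uniqueness of the optimal shape only among rectangles.

\subsection{Contents}
Section \ref{sec:system} contains the analysis of the system \eqref{eq:sys} on smooth domains. In section \ref{sec:ground}, we construct ground states with the reflection property on rectilinear sets and compute the first variation of their energy. Rectangles are treated in section \ref{sec:rect}. Steiner symmetrization and its consequences for polygons are the subject of section \ref{sec:steiner}.

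\subsection{Notation}
We write $\|\cdot\|$ for the ${\rm L}^2$-norm, $\nabla^\perp:=(-\partial_2,\partial_1)$, and $\curl A:=\partial_1A_2-\partial_2A_1$. Open sets are nonempty but need not be connected. Functions in ${\rm H}^1_0$ are extended by zero. A \emph{hole} of $\Omega$ is a bounded component of $\R^2\setminus\Omega$.

Our deformations can create holes, so we allow arbitrary fluxes through them. Let $\AAA(\Omega)$ be the set of $A\in C^\infty(\Omega;\R^2)$ with $\curl A=b$, and put
\begin{equation}\label{eq:Lambda}
\Lambda(\Omega):=\inf\{\EE_A(u):\ A\in\AAA(\Omega),\ u\in C_0^\infty(\Omega),\ \|u\|=1\}.
\end{equation}
Then $\Lambda(\Omega)\le\lambda(\Omega)$. By gauge invariance, equality holds if $\Omega$ is bounded and has no holes.

\section{Properties of the stream function system}\label{sec:system}

A \emph{positive solution} of \eqref{eq:sys} is a pair of strictly positive $C^2$ functions. Such a pair is smooth by elliptic regularity. We associate with it
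\begin{equation}\label{eq:defs}
\rho:=\frac{p+q}2,\qquad F:=\frac{p-q}2,\qquad w:=\rho^{1/2},\qquad \ba:=-\frac{\nabla^\perp F}{2\rho}.
\end{equation}

\subsection{Positive solutions give lower bounds}

\begin{lemma}\label{lm:lower}
Let $(p,q)$ be a positive solution of \eqref{eq:sys} in an open set $V$. Then
\begin{equation}\label{eq:w}
\curl\ba=b,\qquad -\Delta w+|\ba|^2w=\mu w .
\end{equation}
Moreover, $\Lambda(U)\ge\mu$ for every open set $U\subset V$.
\end{lemma}

\begin{proof}
1. The difference and the sum of the two equations are
$$
\Delta F=\frac{\nabla\rho\cdot\nabla F}{\rho}-2b\rho,\qquad
\Delta\rho=\frac{|\nabla\rho|^2+|\nabla F|^2}{2\rho}-2\mu\rho .
$$
The first one says that $\curl\ba=-\dv(\nabla F/2\rho)=b$. The second one becomes the equation for $w$ on substituting $\rho=w^2$ and $|\nabla F|=2\rho|\ba|$.

2. Let $A\in\AAA(U)$ and $u\in C_0^\infty(U)$. Put $v:=u/w$ and $D:=\nabla-i(A-\ba)$. The components $D_1,D_2$ commute because $\curl(A-\ba)=0$. Hence $J:=\im(\bar vDv)$ satisfies $\curl J=2\im(\overline{D_1v}\,D_2v)$.

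From $(\nabla-iA)u=wDv+v(\nabla w-i\ba w)$ we get
$$
|(\nabla-iA)u|^2=\rho|Dv|^2+|v|^2\big(|\nabla w|^2+|\ba|^2\rho\big)+w\nabla w\cdot\nabla|v|^2+\nabla^\perp F\cdot J .
$$
By \eqref{eq:w}, the second and third terms together integrate to $\mu\|u\|^2$. The last term integrates to $-\int F\curl J$. Since
$$
|D_1v\pm iD_2v|^2=|Dv|^2\mp2\im(\overline{D_1v}\,D_2v),
$$
we arrive at
\begin{equation}\label{eq:split}
\EE_A(u)-\mu\|u\|^2=\frac12\int_U\Big(p\,|D_1v+iD_2v|^2+q\,|D_1v-iD_2v|^2\Big)\ge0 .
\end{equation}
This proves the lemma.
\end{proof}

\subsection{A comparison principle}

We use the weak minimum principle in the following form. If $G$ is a bounded open set, $c$ is a bounded vector field, and $f\in C^2(G)\cap C(\overline G)$ satisfies $\Delta f-c\cdot\nabla f\le0$, then $f\ge\min_{\partial G}f$; see \cite[Theorem 3.1]{GT}.

\begin{lemma}\label{lm:comp}
Let $\mu\ge b$, and let $(p,q)$ and $(\tilde p,\tilde q)$ be solutions of \eqref{eq:sys} in a bounded open set $G$ that are $C^2$ and positive on $\overline G$. If $p\le\tilde p$ and $q\le\tilde q$ on $\partial G$, then the same inequalities hold in $G$.
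\end{lemma}

\begin{proof}
Let $\kappa$ be the maximum of $\max(p/\tilde p,q/\tilde q)$ over $\overline G$, and suppose that $\kappa>1$. The pair $(P,Q):=\kappa(\tilde p,\tilde q)$ solves \eqref{eq:sys}, and $P+Q\ge p+q$. Therefore
$$
\Delta(P-p)\le\frac{|\nabla P|^2-|\nabla p|^2}{p+q}=\frac{\nabla P+\nabla p}{p+q}\cdot\nabla(P-p).
$$
The minimum principle gives $P-p\ge(\kappa-1)\min\tilde p>0$ on $\overline G$. Because $\mu-b\ge0$, the same argument gives $Q-q>0$ on $\overline G$. This contradicts the definition of $\kappa$.
\end{proof}

\subsection{Existence of solutions up to the ground state energy}

We need the following classical estimate; see \cite{AC}. Let $V$ be bounded and smooth, and let $2<r<\infty$. If $f\in C^2(\overline V)$ vanishes on $\partial V$, and
\begin{equation}\label{eq:AC}
|f|\le M,\qquad|\Delta f|\le M(1+|\nabla f|^2),
\end{equation}
then $\|f\|_{{\rm W}^{2,r}(V)}$ is bounded by a constant depending only on $M$, $r$, and $V$.

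\begin{pr}\label{pr:exist}
Let $V$ be a bounded open set with smooth boundary. Then $\Lambda(V)>b$. For each $\mu\in[b,\Lambda(V))$, the system \eqref{eq:sys} has a solution $p,q\in C^\infty(\overline V)$ with $p,q\ge1$ in $V$ and $p=q=1$ on $\partial V$. The function $z:=w-1\ge0$ has the following properties.
\begin{enumerate}
\item $\EE_\ba(z)\le\mu\|z\|^2+\mu|V|^{1/2}\|z\|$.
\item $\|z\|\to\infty$ as $\mu\uparrow\Lambda(V)$.
\item $z\le z\circ\sigma_H$ on $V\cap H$ for every half-plane $H$ that is reflecting for $V$.
\end{enumerate}
\end{pr}

\begin{proof}
1. Fix $\gamma\in(0,1)$. Let $I$ be the set of $\mu\ge b$ for which \eqref{eq:sys} has a positive solution in $C^{2,\gamma}(\overline V)$ with boundary values $p=q=1$. Such a solution is unique by Lemma \ref{lm:comp}, and it is smooth on $\overline V$ by Schauder theory. The minimum principle, with $c=\nabla p/(p+q)$ and with $c=\nabla q/(p+q)$, gives $p,q\ge1$.

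Let $\tau$ solve $-\Delta\tau=1$ in $V$, with $\tau=0$ on $\partial V$. Direct substitution shows that
$$
p=2e^{2b\tau}-1,\qquad q=1,
$$
is a solution for $\mu=b$. Thus $b\in I$. By Lemma \ref{lm:lower}, $I\subset[b,\Lambda(V)]$.

2. We prove that $I$ is open in $[b,\infty)$. Write $s:=p+q$. The linearization of \eqref{eq:sys} at a solution is
$$
L\begin{pmatrix}f\\g\end{pmatrix}=
\begin{pmatrix}
\Delta f-2s^{-1}\nabla p\cdot\nabla f+(s^{-2}|\nabla p|^2+\mu+b)(f+g)\\[2pt]
\Delta g-2s^{-1}\nabla q\cdot\nabla g+(s^{-2}|\nabla q|^2+\mu-b)(f+g)
\end{pmatrix}.
$$
With Dirichlet conditions, it is Fredholm of index zero from $C^{2,\gamma}$ to $C^{0,\gamma}$. By homogeneity, $L(p,q)=0$.

Let $L(f,g)=0$ with $f=g=0$ on $\partial V$, and suppose that $\kappa:=\max_{\overline V}\max(f/p,g/q)$ is positive. The pair $(\kappa p-f,\kappa q-g)$ is nonnegative and is annihilated by $L$. The coefficients of $f+g$ in $L$ are nonnegative. The minimum principle therefore shows that both components are at least $\kappa$, which is their boundary value. This contradicts the definition of $\kappa$. Hence $f,g\le0$, and changing signs gives $f=g=0$.

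The implicit function theorem now shows that $I$ is open. In particular, $\Lambda(V)\notin I$ and $\Lambda(V)>b$.

3. For $\mu\in I$, equation \eqref{eq:w} reads $-\Delta z+|\ba|^2z-\mu z=\mu-|\ba|^2$. Multiplying by $z\ge0$ and integrating gives (1). Since $\ba\in\AAA(V)$ is smooth on $\overline V$ and $z\in{\rm H}^1_0(V)$, we also have $\EE_\ba(z)\ge\Lambda(V)\|z\|^2$. Hence
\begin{equation}\label{eq:L2}
(\Lambda(V)-\mu)\|z\|\le\mu|V|^{1/2}.
\end{equation}

4. Suppose that $\mu_n\in I$, that $\mu_n\to\mu$, and that $\|z_n\|$ is bounded. We claim that $\mu\in I$. We have $-\Delta z_n\le\mu_n(z_n+1)$. The Dirichlet Green operator of $V$ is positive and maps ${\rm L}^2$ into ${\rm L}^\infty$, so $z_n$ is uniformly bounded. Consequently $1\le p_n,q_n\le2w_n^2\le C$.

Both $p_n-1$ and $q_n-1$ then satisfy \eqref{eq:AC} with a fixed $M$. They are thus bounded in ${\rm W}^{2,r}(V)$ for all finite $r$, and Schauder estimates bound them in $C^{3}(\overline V)$. A subsequence converges to a solution at energy $\mu$, which proves the claim.

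By \eqref{eq:L2} and the claim, $I$ is closed in $[b,\Lambda(V))$, so $I=[b,\Lambda(V))$. The claim also gives (2), because $\Lambda(V)\notin I$.

5. Let $H$ be reflecting for $V$, and put $G:=V\cap H$. The pair $(p\circ\sigma_H,q\circ\sigma_H)$ solves \eqref{eq:sys} in $G$. It equals $(p,q)$ on $\partial G\cap\partial H$. On the rest of $\partial G$, we have $p=q=1$, while the reflected functions are at least $1$. Lemma \ref{lm:comp} gives $p\le p\circ\sigma_H$ and $q\le q\circ\sigma_H$ in $G$. This proves (3).
\end{proof}

\section{Ground states: compactness, reflections, and first variation}\label{sec:ground}

A \emph{rectilinear set} is the interior of a finite union of nondegenerate closed rectangles with sides parallel to the axes. Throughout this section, $\Omega$ is such a set. Its boundary is flat away from finitely many vertices, and there is an exterior quadrant at each vertex. Points have zero capacity, so a function in ${\rm H}^1(\R^2)$ that vanishes almost everywhere outside $\overline\Omega$ belongs to ${\rm H}^1_0(\Omega)$.

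Choose a point in each bounded component of $\R^2\setminus\overline\Omega$, and call this finite set $\Sigma=\{c_1,\dots,c_J\}$. It meets every hole of $\Omega$. Let $\theta_j$ be the polar angle about $c_j$. For $\alpha\in[0,1]^J$, put
$$
A_\alpha:=A_0+\sum_{j=1}^J\alpha_j\nabla\theta_j .
$$
This potential is smooth off $\Sigma$ and has curl $b$ there.

\subsection{Compactness and semicontinuity}

\begin{lemma}\label{lm:compact}
Let $V_n\subset\R^2\setminus\Sigma$ be open subsets of a fixed disk. Assume that $\Sigma$ meets every hole of $V_n$, and that each compact subset of $\R^2\setminus\overline\Omega$ is disjoint from $V_n$ for large $n$. Let $A_n\in\AAA(V_n)$ and $u_n\in C_0^\infty(V_n)$ satisfy $\|u_n\|=1$ and $\liminf\EE_{A_n}(u_n)\le E<\infty$.

Then there are $\alpha\in[0,1]^J$ and $u\in{\rm H}^1_0(\Omega)$ with $\|u\|=1$ and $\EE_{A_\alpha}(u)\le E$, such that $|u_n|\to|u|$ in ${\rm L}^2$ along a subsequence.
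\end{lemma}

\begin{proof}
The field $A_n-A_0$ is curl free in $V_n$. Its circulation along a cycle in $V_n$ is therefore a linear function of the winding numbers of the cycle about the points of $\Sigma$. Hence $A_n-A_0$ is a gradient plus a real combination of the $\nabla\theta_j$. The gradient and the integer parts of the coefficients can be removed by a gauge transformation, which does not change $|u_n|$. So we may assume that $A_n=A_{\alpha_n}$ with $\alpha_n\in[0,1]^J$.

For large $n$, the sets $V_n$ stay away from $\Sigma$, and these potentials are uniformly bounded on $V_n$. Along a subsequence, $\alpha_n\to\alpha$, and $u_n\to u$ weakly in ${\rm H}^1(\R^2)$ and strongly in ${\rm L}^2$. The limit vanishes outside $\overline\Omega$. Weak lower semicontinuity gives $\EE_{A_\alpha}(u)\le E$.
\end{proof}

\begin{lemma}\label{lm:lsc}
For every $\eta>0$, there is an open set $V\supset\overline\Omega$ such that $\Lambda(U)\ge\Lambda(\Omega)-\eta$ for all open sets $U\subset V$.
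\end{lemma}

\begin{proof}
Take a smooth open set that contains $\overline\Omega$ and lies in its $1/n$-neighborhood. Fill in those of its holes that miss $\Sigma$, and call the result $V_n$. Each closed disk in $\R^2\setminus\overline\Omega$ can be joined to $\Sigma$ or to infinity by a path in $\R^2\setminus\overline\Omega$. It is therefore disjoint from $V_n$ for large $n$.

Lemma \ref{lm:compact} applies and gives $\liminf\Lambda(V_n)\ge\Lambda(\Omega)$. By Proposition \ref{pr:exist} and Lemma \ref{lm:lower}, $\Lambda(U)\ge\Lambda(V_n)$ for all open $U\subset V_n$. It suffices to take $V=V_n$ with $n$ large.
\end{proof}

\subsection{The reflection inequality}

\begin{pr}\label{pr:reflect}
There are $\alpha\in[0,1]^J$ and a normalized Dirichlet eigenfunction $u$ of $(-i\nabla-A_\alpha)^2$ on $\Omega$, with eigenvalue $\Lambda(\Omega)$, such that
\begin{equation}\label{eq:reflect}
|u|\le|u|\circ\sigma_H\quad\text{on }\Omega\cap H
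\end{equation}
for every half-plane $H$ that is reflecting for $\Omega$.
\end{pr}

\begin{proof}
1. Let $\tau\in C(\overline\Omega)$ solve $-\Delta\tau=1$ in $\Omega$, with $\tau=0$ on $\partial\Omega$. Choose regular values $\eps_n\downarrow0$ of $\tau$, and put $V_n:=\{\tau>\eps_n\}$. These smooth sets exhaust $\Omega$. Any test pair $(A,u)$ for $\Lambda(\Omega)$ is thus a test pair for $\Lambda(V_n)$ when $n$ is large. Hence
$$
\limsup\Lambda(V_n)\le\Lambda(\Omega).
$$

A hole of $V_n$ cannot lie inside $\Omega$, since $\tau$ would then exceed $\eps_n$ in its interior. So it contains a hole of $\Omega$, and it meets $\Sigma$.

If $H$ is reflecting for $\Omega$, then $\tau\circ\sigma_H-\tau$ is harmonic in $\Omega\cap H$ and nonnegative on its boundary. It is therefore nonnegative, and $H$ is reflecting for every $V_n$.

2. Apply Proposition \ref{pr:exist} on $V_n$, choosing $\mu_n<\Lambda(V_n)$ so that $\|z_n\|\ge n$. By part (1) of that proposition, the normalized functions $\hat z_n:=z_n/\|z_n\|$ satisfy
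$$
\limsup\EE_{\ba_n}(\hat z_n)\le\Lambda(\Omega).
$$
By part (3), $\hat z_n\le\hat z_n\circ\sigma_H$ on $H$ for every $H$ that is reflecting for $\Omega$.

We approximate $\hat z_n$ by normalized functions in $C_0^\infty(V_n)$, within $1/n$ in norm and in energy, and apply Lemma \ref{lm:compact}. This gives $\alpha$ and a normalized $u\in{\rm H}^1_0(\Omega)$ with $\EE_{A_\alpha}(u)\le\Lambda(\Omega)$. By \eqref{eq:Lambda}, equality holds and $u$ is a ground state for $A_\alpha$. Inequality \eqref{eq:reflect} passes to the ${\rm L}^2$-limit, and it holds pointwise because $u$ is smooth in $\Omega$.
\end{proof}

\subsection{The first variation as a boundary term}

We check that the vertices do not contribute to Hadamard's formula. Let $\nu$ denote the outer unit normal.

\begin{lemma}\label{lm:hadamard}
Let $u$ be as in Proposition \ref{pr:reflect}. Let $\Phi_s$ be a smooth family of diffeomorphisms of $\R^2$ with $\Phi_0={\rm id}$ and $\partial_s\Phi_s|_{s=0}=X$. Then, as $s\to0$,
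\begin{equation}\label{eq:hadamard}
\Lambda(\Phi_s(\Omega))\le\Lambda(\Omega)-s\int_{\partial\Omega}|\partial_\nu u|^2\,X\cdot\nu+o(s).
\end{equation}
At a vertex where $\Omega$ coincides locally with a quadrant, $\nabla u$ tends to zero.
\end{lemma}

\begin{proof}
1. Write $\Lambda:=\Lambda(\Omega)$. Away from the vertices, $u$ is smooth up to the boundary. Kato's inequality gives $-\Delta|u|\le\Lambda|u|$, so $u$ is bounded.

Near a vertex, $\Omega$ lies in a sector $|\theta|<3\pi/4$, in suitable polar coordinates. On this sector the function $r^{3/5}\cos(5\theta/8)$ is positive, and minus its Laplacian is bounded below by a positive constant for $r<1$. Comparison gives $|u|\le Cr^{3/5}$. Rescaled elliptic estimates on annuli, where the boundary is flat, then give
\begin{equation}\label{eq:grad}
|\nabla u|\le Cr^{-2/5}.
\end{equation}
For a quadrant $|\theta|<\pi/4$, the barrier $r^{3/2}\cos(7\theta/4)$ gives $|\nabla u|\le Cr^{1/2}$ in the same way.

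2. For small $s$, the potential $A_\alpha$ is smooth on the closure of $\Phi_s(\Omega)$, and $u_s:=u\circ\Phi_s^{-1}$ belongs to ${\rm H}^1_0(\Phi_s(\Omega))$. A change of variables shows that
$$
\EE_{A_\alpha}(u_s)-\Lambda\|u_s\|^2=s\,\mathcal D(X)+O(s^2),
$$
where $\mathcal D$ is linear and
\begin{equation}\label{eq:Dbound}
|\mathcal D(X)|\le C\int_\Omega(|X|+|\nabla X|)(|\nabla u|^2+|u|^2).
\end{equation}
Since $\|u_s\|^2=1+O(s)$, it remains to compute $\mathcal D(X)$.

Suppose first that $X$ vanishes near the vertices. The motion of the boundary contributes $\int_{\partial\Omega}|\partial_\nu u|^2X\cdot\nu$. By Green's formula, the variation $-X\cdot\nabla u$ of the function contributes $-2$ times this quantity. So
$$
\mathcal D(X)=-\int_{\partial\Omega}|\partial_\nu u|^2X\cdot\nu .
$$
For general $X$, cut off at distance $r$ from the vertices. By \eqref{eq:grad} and \eqref{eq:Dbound}, both sides of this identity change by $O(r^{1/5})$. Letting $r\downarrow0$ completes the proof.
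\end{proof}

\section{Rectangles: strict monotonicity in the aspect ratio}\label{sec:rect}

\begin{thm}\label{thm:rect}
For every $b>0$, the eigenvalue $\lambda$ of a rectangle of fixed area is a strictly increasing function of the ratio of its longer side to its shorter side. In particular, the square is the unique minimizer among rectangles of given area, and among rectangles of given perimeter.
\end{thm}

\begin{proof}
1. Let $R:=(-\ell,\ell)\times(-h,h)$ with $\ell>h$. There are no holes, so $\Lambda=\lambda$. Let $u$ be given by Proposition \ref{pr:reflect}. The four half-planes bounded by the axes are reflecting, so $|u|$ is even in $x$ and in $y$. Define
$$
f(r):=|\partial_\nu u(\ell-r,h)|^2,\quad 0<r\le\ell,\qquad
g(r):=|\partial_\nu u(\ell,h-r)|^2,\quad 0<r\le h .
$$
On the sides, $|\partial_\nu u|$ is the limit of $|u|$ divided by the distance to the side. Inequalities for $|u|$ therefore pass to $f$ and $g$.

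2. For $t>0$, the half-plane $\{x>t\}$ is reflecting. Hence $|u|$ is nonincreasing in $x\ge0$, and $f$ is nondecreasing. By Lemma \ref{lm:hadamard}, $f(r)\to0$ as $r\downarrow0$. The function $f$ does not vanish identically, for otherwise $u=0$ by unique continuation from the boundary. So $f$ is not constant, and
\begin{equation}\label{eq:means}
\frac1h\int_0^hf<\frac1\ell\int_0^\ell f .
\end{equation}

3. The half-plane $\{x-\ell>y-h\}$ meets $R$ in the triangle with vertices $(\ell,h)$, $(\ell,-h)$, and $(\ell-2h,-h)$. The mirror image of this triangle lies in $R$, so the half-plane is reflecting. The reflection sends $(\ell-\eps,h-r)$ to $(\ell-r,h-\eps)$. Thus $g\le f$ on $(0,h]$.

4. Apply Lemma \ref{lm:hadamard} with $\Phi_s(x,y):=(e^{-s}x,e^sy)$. We have $X\cdot\nu=-\ell$ on the vertical sides and $X\cdot\nu=h$ on the horizontal sides. Therefore
$$
\limsup_{s\downarrow0}\frac{\lambda(\Phi_s(R))-\lambda(R)}s\le4\ell h\left(\frac1h\int_0^hg-\frac1\ell\int_0^\ell f\right)<0,
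$$
by step 3 and \eqref{eq:means}. The function $s\mapsto\lambda(\Phi_s(R))$ is continuous, as a change of variables shows. The last inequality applies at each $s$ for which $\Phi_s(R)$ is wider than it is high. So this function decreases strictly until the rectangle becomes a square.

Finally, among rectangles of given perimeter, the square has the largest area. The last assertion thus follows from the area result and domain monotonicity.
\end{proof}

\section{Steiner symmetrization and optimal polygons}\label{sec:steiner}

\subsection{Statement of the result}

\begin{thm}\label{thm:steiner}
For every $b>0$ and every open set $\Omega\subset\R^2$,
$$
\lambda(\Omega^*)\le\Lambda(\Omega)\le\lambda(\Omega).
$$
\end{thm}

The first inequality shows that the conclusion survives the insertion of arbitrary fluxes through the holes of $\Omega$. By rotation invariance, the theorem applies to symmetrization along chords in any direction.

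\begin{follow}\label{cor:polygons}
For every $b>0$, the equilateral triangle minimizes $\lambda$ among triangles of given area. The square minimizes $\lambda$ among all simple quadrilaterals of given area, convex or not.
\end{follow}

\subsection{A continuous symmetrization of rectilinear sets}\label{subsec:flow}

Let $K\subset\R$ be a finite union of disjoint nondegenerate compact intervals. We define sets $K(t)$ by sweeping a point $t$ from left to right, with $K(t)=K$ for very negative $t$. The rules are as follows.
\begin{itemize}
\item When $t$ reaches the midpoint of the leftmost interval, that interval starts to move with unit speed, so that it remains centered at $t$.
\item All other intervals stay at rest.
\item When the moving interval touches the next one, the two form a single interval. Its midpoint lies to the right of $t$, and it rests until $t$ reaches this midpoint.
\end{itemize}
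There are finitely many such events. The measure of $K(t)$ is constant, and the midpoint of its leftmost interval is never less than $t$. For large $t$, the set $K(t)$ is a single interval centered at $t$.

A rectilinear set $U$ is the interior of $\bigcup_{i=1}^NK_i\times[y_{i-1},y_i]$, where $y_0<\dots<y_N$ and each $K_i$ is either empty or of the above type. Let $U_t$ be the interior of
$$
\bigcup_{i=1}^NK_i(t)\times[y_{i-1},y_i].
$$
The part of $K_i(t)$ to the left of $t$ lies in its leftmost interval, and so does the mirror image of that part. Hence
\begin{equation}\label{eq:cap}
\{x<t\}\ \text{is reflecting for}\ U_t .
\end{equation}

We call $t$ \emph{exceptional} if, at time $t$, an interval starts to move, two intervals merge, or an endpoint of a moving interval equals an endpoint of a resting interval in some row. The endpoints have speed $0$ or $1$, so there are finitely many exceptional times.

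\subsection{Proof of Theorem \ref{thm:steiner}}

We show in three parts that $t\mapsto\Lambda(U_t)$ is nonincreasing, and we pass to general open sets in the fourth.

\subsubsection{Part I: The derivative at nonexceptional times}
Let $t$ be nonexceptional. Choose $\varphi\in C_0^\infty(\R)$ equal to $1$ near the endpoints of the moving intervals, and equal to $0$ near those of the resting intervals. For small $s>0$, the diffeomorphism $\Phi_s(x,y):=(x+s\varphi(x),y)$ maps $U_t$ onto $U_{t+s}$.

Let $u$ be given by Proposition \ref{pr:reflect} for $U_t$. The normal component of $X=(\varphi,0)$ vanishes on the horizontal sides and on the resting vertical sides. In a row with a moving interval, that interval has the form $[t-\ell_i,t+\ell_i]$. Lemma \ref{lm:hadamard} gives
\begin{multline*}
\Lambda(U_{t+s})-\Lambda(U_t)\\
\le s\sum_i\int_{y_{i-1}}^{y_i}\Big(|\partial_\nu u(t-\ell_i,y)|^2-|\partial_\nu u(t+\ell_i,y)|^2\Big)dy+o(s),
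\end{multline*}
where the sum runs over these rows. By \eqref{eq:cap} and \eqref{eq:reflect},
$$
|u(t-\ell_i+\eps,y)|\le|u(t+\ell_i-\eps,y)|
$$
for small $\eps>0$. Dividing by $\eps$ and letting $\eps\downarrow0$, we see that each integrand is nonpositive. Therefore
\begin{equation}\label{eq:dini}
\limsup_{s\downarrow0}\frac{\Lambda(U_{t+s})-\Lambda(U_t)}s\le0 .
\end{equation}

\subsubsection{Part II: Semicontinuity at all times}
Let $t$ be arbitrary. Any neighborhood of $\overline{U_t}$ contains $U_r$ for $r$ close to $t$. Lemma \ref{lm:lsc} thus gives
\begin{equation}\label{eq:lsc}
\Lambda(U_t)\le\liminf_{r\to t}\Lambda(U_r).
\end{equation}
Next, take $\alpha$ and $u$ from Proposition \ref{pr:reflect} for $U_t$, and approximate $u$ in ${\rm H}^1$ by a function in $C_0^\infty(U_t)$. For $r>t$ close to $t$, the support of this function lies in $U_r$, and $A_\alpha\in\AAA(U_r)$. Hence
\begin{equation}\label{eq:usc}
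\limsup_{r\downarrow t}\Lambda(U_r)\le\Lambda(U_t).
\end{equation}

\subsubsection{Part III: Monotonicity}
Let $t'<t''$, and assume that $(t',t'')$ contains no exceptional time. Fix $t\in(t',t'')$ and $\eta>0$. By \eqref{eq:lsc}, the set
$$
\{r\in[t,t'']:\ \Lambda(U_r)\le\Lambda(U_t)+\eta(r-t)\}
$$
has a largest element. By \eqref{eq:dini}, this element is $t''$. We let $\eta\downarrow0$, and then let $t\downarrow t'$ using \eqref{eq:usc}. This yields $\Lambda(U_{t''})\le\Lambda(U_{t'})$. As there are finitely many exceptional times, $\Lambda(U_t)$ is nonincreasing on $\R$.

For large $t$, the set $U_t$ is a translate of the interior $U^\sharp$ of
$$
\bigcup_{i:\,K_i\ne\emptyset}\big[-|K_i|/2,|K_i|/2\big]\times[y_{i-1},y_i].
$$
Every point outside $U^\sharp$ is joined to infinity by a horizontal ray outside $U^\sharp$. So $U^\sharp$ has no holes, and we conclude that
\begin{equation}\label{eq:sharp}
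\lambda(U^\sharp)=\Lambda(U^\sharp)\le\Lambda(U).
\end{equation}

\subsubsection{Part IV: General open sets}
Let $A\in\AAA(\Omega)$, and let $u\in C_0^\infty(\Omega)$ be normalized. Using a fine square grid, choose a rectilinear set $U$ that contains the support of $u$ and satisfies $\overline U\subset\Omega$.

If $K_i\neq\emptyset$ and $y\in[y_{i-1},y_i]$, then $K_i$ is a compact subset of the open set $\Omega^y$. So $|K_i|<|\Omega^y|$, which shows that $U^\sharp\subset\Omega^*$. By \eqref{eq:sharp},
$$
\lambda(\Omega^*)\le\lambda(U^\sharp)\le\Lambda(U)\le\EE_A(u).
$$
Taking the infimum over $A$ and $u$ proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:polygons}}

The geometric constructions are those of P\'olya and Szeg\H{o} \cite{PS}.

1. A simple quadrilateral has an interior diagonal. Symmetrization along chords parallel to this diagonal gives a kite. Symmetrization along chords parallel to the axis of the kite gives a rhombus. Symmetrization along chords parallel to a side of the rhombus gives a rectangle. These steps preserve the area, and by Theorem \ref{thm:steiner} they do not increase $\lambda$. Theorem \ref{thm:rect} then gives the result for quadrilaterals.

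2. Let $T_0$ be a triangle of area $S$. Symmetrization along chords parallel to one side gives an isosceles triangle $T_1$ with that side as its base. Define $T_{n+1}$ by symmetrizing $T_n$ along chords parallel to one of its legs.

Let $d_n$ be the base length of $T_n$, and put $x_n:=\sqrt3\,d_n^2/(4S)$. Then
$$
x_{n+1}=\frac{x_n}4+\frac3{4x_n}\ge\frac{\sqrt3}2,\qquad
x_{n+1}-1=\frac{x_n-3}{4x_n}\,(x_n-1).
$$
For $x\ge\sqrt3/2$, we have $|x-3|/(4x)<2/3$. Hence $x_n\to1$. Up to Euclidean motions, $T_n$ thus converges to the equilateral triangle $T$ of area $S$ centered at the origin.

For each $r>1$, we have $T_n\subset rT$ when $n$ is large. Theorem \ref{thm:steiner} gives
$$
\lambda(T_0)\ge\lambda(T_n)\ge\lambda(rT).
$$
By a change of variables, $\lambda(rT)\to\lambda(T)$ as $r\downarrow1$. This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AJR} A.~Aftalion, R.~L.~Jerrard, J.~Royo-Letelier, Non-existence of vortices in the small density region of a condensate, \emph{J. Funct. Anal.} \textbf{260} (2011), 2387--2406.

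\bibitem{AC} H.~Amann, M.~G.~Crandall, On some existence theorems for semi-linear elliptic equations, \emph{Indiana Univ. Math. J.} \textbf{27} (1978), 779--790.

\bibitem{CR} M.~Correggi, N.~Rougerie, On the Ginzburg--Landau functional in the surface superconductivity regime, \emph{Comm. Math. Phys.} \textbf{332} (2014), 1297--1343.

\bibitem{DHS} N.~Dombrowski, P.~D.~Hislop, E.~Soccorsi, Edge currents and eigenvalue estimates for magnetic barrier Schr\"odinger operators, arXiv:1309.4548.

\bibitem{Er} L.~Erd\H{o}s, Rayleigh-type isoperimetric inequality with a homogeneous magnetic field, \emph{Calc. Var. Partial Differential Equations} \textbf{4} (1996), 283--292.

\bibitem{GJM} R.~Ghanta, L.~Junge, L.~Morin, Quantitative magnetic isoperimetric inequality, \emph{J. Spectr. Theory} \textbf{14} (2024).

\bibitem{GT} D.~Gilbarg, N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

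\bibitem{HKK} E.~M.~Harrell, P.~Kr\"oger, K.~Kurata, On the placement of an obstacle or a well so as to optimize the fundamental eigenvalue, \emph{SIAM J. Math. Anal.} \textbf{33} (2001), 240--259.

\bibitem{HLXY} Y.~Huang, Q.~Li, S.~Xie, H.~Yang, Flow approach on the monotonicity of shape functionals, arXiv:2502.09485.

\bibitem{Iw} A.~Iwatsuka, Examples of absolutely continuous Schr\"odinger operators in magnetic fields, \emph{Publ. Res. Inst. Math. Sci.} \textbf{21} (1985), 385--401.

\bibitem{Kr} D.~Krej\v{c}i\v{r}\'{\i}k, Is the optimal magnetic rectangle a square?, preprint (2025).

\bibitem{LM} L.~Lassoued, P.~Mironescu, Ginzburg--Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} \textbf{77} (1999), 1--26.

\bibitem{LLR} R.~S.~Laugesen, J.~Liang, A.~Roy, Sums of magnetic eigenvalues are maximal on rotationally symmetric domains, \emph{Ann. Henri Poincar\'e} \textbf{13} (2012), 731--750.

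\bibitem{PS} G.~P\'olya, G.~Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{So} A.~Yu.~Solynin, Continuous symmetrization via polarization, \emph{St. Petersburg Math. J.} \textbf{24} (2013), 117--166.

\bibitem{Tr} W.~C.~Troy, Symmetry properties in systems of semilinear elliptic equations, \emph{J. Differential Equations} \textbf{42} (1981), 400--413.

\bibitem{Vu} T.~Vu, Magnetic Neumann Laplacian on rectangles, arXiv:2608.03843.

\end{thebibliography}

\end{document}
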